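\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

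\title[Solitary waves with compact vorticity at every speed]{Solitary water waves with compactly supported vorticity at every speed, with or without surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct two-dimensional solitary waves with compactly supported vorticity on water of infinite depth, for every gravitational constant $g\ge0$, every surface tension $\sigma\ge0$, and every wave speed $c\neq0$. The vorticity can be a sum of six point vortices or a $C^\infty$ function. Earlier constructions required that no linear wave travel at speed $c$. That excludes pure gravity waves, pure capillary waves, and capillary-gravity waves with $c^4\ge4g\sigma$. For pure gravity we also obtain, at every speed, solitary waves whose surface overhangs.
\end{abstract}

\maketitle

\section{Introduction}

Consider a wave moving with speed $c$ through a two-dimensional ideal fluid of infinite depth. In the frame of the wave the fluid occupies a fixed domain $\Omega$, and the relative velocity $\bu$ and the pressure $p$ satisfy
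\begin{equation}\label{euler}
(\bu\cdot\nabla)\bu+\nabla p+g\be_2=0,\qquad \nabla\cdot\bu=0\qquad\text{in }\Omega,
\end{equation}
together with the kinematic and dynamic conditions
\begin{equation}\label{bc}
\bu\cdot N=0,\qquad p=\sigma\kappa\qquad\text{on }\p\Omega .
\end{equation}
Here $g\ge0$ is the acceleration of gravity, $\sigma\ge0$ is the surface tension, $N$ is the normal, and $\kappa$ is the curvature. Where the surface is a graph $x_2=\eta(x_1)$, we have $\kappa=-\eta''(1+\eta'^2)^{-3/2}$. The wave is \emph{solitary} if $\p\Omega$ is asymptotic to $\{x_2=0\}$ and $\bu\to-c\be_1$ at infinity.

We look for solitary waves whose vorticity $\omega=\p_1u_2-\p_2u_1$ has compact support, in one of two senses.
\begin{itemize}
\item[(PtV)] $\omega=\sum_j\gamma_j\delta_{z_j}$ is a finite sum of point vortices. Equation \eqref{euler} holds away from them, and each is at rest in the moving frame: with $z=x_1+ix_2$,
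\begin{equation}\label{kirchhoff}
u_1-iu_2=\frac{\gamma_j}{2\pi i(z-z_j)}+O(|z-z_j|)\qquad\text{as }z\to z_j .
\end{equation}
\item[(Sm)] $\omega\in C_c^\infty(\Omega)$, and $(\bu,p)$ is a smooth solution.
\end{itemize}

Shatah, Walsh, and Zeng \cite{SWZ} gave the first such waves in deep water. For $g,\sigma>0$ they found slow solitary waves carrying a weak point vortex or a small vortex patch, and they continued the periodic point vortex waves globally. The far field of the solitary waves was determined in \cite{CWW}, their stability was studied in \cite{VWW}, and Le \cite{Le} treated a vortex pair in the same regime. The most recent deep-water results are those of Du and Zou \cite{DZ1,DZ2}. They fix the circulation, construct slow waves, regularize the vortex, and continue the branch globally within the range
\[
g,\sigma>0,\qquad 0<|c|<(4g\sigma)^{1/4}.
\]
In finite depth, solitary waves with localized vorticity are constructed in \cite{Var,EWZ,SlWZ} with surface tension. Chen, Varholm, Walsh, and Wheeler \cite{CVWW} construct them without surface tension, at supercritical speeds. For $g=\sigma=0$, Crowdy \cite{Cro} found exact solutions, among them a deep-water solitary wave with a vortex pair.

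These results all concern speeds at which no linear wave can travel. In deep water, a linear wave with wavenumber $k>0$ has speed $c$ when
\begin{equation}\label{dispersion}
c^2k=g+\sigma k^2 .
\end{equation}
This has a root for every $c\ne0$ if exactly one of $g,\sigma$ vanishes. If both are positive, it has a root when $c^4\ge4g\sigma$. In these \emph{resonant} regimes the linearized problem is not invertible, and a submerged vortex is expected to shed a wave train that does not decay. Without vorticity there are no deep-water solitary waves at all for pure gravity or pure capillarity, by theorems of Hur \cite{Hur} and Ifrim and Tataru \cite{IT}. As far as we know, no deep-water solitary wave with localized vorticity has been constructed in any resonant regime. The pure gravity case is expressly left aside in \cite{DZ1}.

We remove both the surface tension hypothesis and the restriction on the speed. Precise statements are in Section \ref{sec:frame}.

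\begin{main}\leavevmode
\begin{enumerate}
\item For all $g\ge0$, $\sigma\ge0$, and $c\ne0$, there are solitary waves of speed $c$ and arbitrarily small positive amplitude that carry six point vortices.
\item If $\sigma=0<g$, then for every $c\neq0$ there are solitary waves of speed $c$ that carry six point vortices and whose surface overhangs.
\item Both statements remain true with vorticity in $C_c^\infty(\Omega)$ in place of the point vortices. These waves have finite energy.
\end{enumerate}
\end{main}

The condition $c\ne0$ cannot be dropped from (1); see Remark \ref{rem:c0}.

The vortices are arranged in three tight counter-rotating pairs. Each pair propels itself at speed $c$, and we place the pairs so that their wave trains cancel. Cancellation by interference is a classical idea, and Shelton and Trinh \cite{ST} studied it asymptotically and numerically for two vortices held in place. Our vortices are free, so each must also be in equilibrium. The vertical force on a pair can be absorbed by a tiny net circulation, but the horizontal force cannot. The main task is to find positions at which both the horizontal forces and the radiation vanish.

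For the surface we use a version of Babenko's equation \cite{Bab,BDT}. Resonant frequencies become solvability conditions, as in Beale's work \cite{Bea}. In part (2), the middle pair is replaced by a small copy of a zero-gravity wave of the kind found in \cite{Cro}. Overhanging gravity waves with constant vorticity were obtained from zero-gravity solutions by Hur and Wheeler \cite{HW} and by D\'avila, del Pino, Musso, and Wheeler \cite{DDMW}. Here gravity is a resonant perturbation, and the two outer pairs are there to cancel the waves it creates. Part (3) is a desingularization in the spirit of \cite{SWZ,SVS,LWZ,DZ1}.

Our waves carry vortices of both signs, and we do not decide whether a single vortex can suffice in a resonant regime. We prove neither uniqueness nor global continuation. The overhanging waves have small height compared with $c^2/g$, and we do not obtain them for $\sigma>0$.

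Section \ref{sec:frame} reduces the problem to finitely many equations. Parts (1), (3), and (2) are proved in Sections \ref{sec:small}, \ref{sec:smooth}, and \ref{sec:over}. Two technical lemmas are proved in the appendices.

\section{Framework and main theorems}\label{sec:frame}

Replacing $(\bu,p,g,\sigma)$ by $(-\bu/c,\,p/c^2,\,g/c^2,\,\sigma/c^2)$, we may assume that $c=-1$, so that $\bu\to\be_1$. All our waves are symmetric about the $x_2$-axis. We write $\C_-$ for the lower half-plane, $\zeta$ for its points, and $\xi$ for points of its boundary. Fourier transforms are normalized by $f(\xi)=\int\hat f(k)e^{ik\xi}\,dk$, so that products become convolutions.

\medskip\noindent{\bf The conformal map.}
For $0<a\le1$ and $n\ge1$, let $W_a^n$ be the Banach space of real functions $u\in W^{n,1}_{\rm loc}[0,\infty)$ that vanish at infinity and satisfy
\[
[u]_n:=\sum_{j=1}^n\int_0^\infty e^{ak}|u^{(j)}(k)|\,dk<\infty .
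\]
The term $j=0$ is left out on purpose. Integrating from infinity gives
\begin{equation}\label{basic}
\sup_k e^{ak}|u^{(j)}(k)|\le[u]_n\quad(0\le j<n),\qquad \int_0^\infty e^{ak}|u|\,dk\le a^{-1}[u]_1 .
\end{equation}
Let $X_a$ be the space of $y$ with $(1+k)y\in W_a^2$, normed by $\|y\|:=[(1+k)y]_2$. By \eqref{basic}, the $L^2$ norm of $e^{ak}(1+k)y$ is at most $a^{-1/2}\|y\|$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{L1}
\int_0^\infty e^{ak}|y|\,dk\le a^{-1/2}\|y\| .
\end{equation}

To $y\in X_a$ we associate
\begin{equation}\label{Z}
Z(\zeta):=\zeta+i\int_0^\infty y(k)e^{-ik\zeta}\,dk,
\end{equation}
which is holomorphic for $\im\zeta<a$. On $\overline{\C_-}$,
\begin{equation}\label{Zest}
|Z-\zeta|\le\frac{\|y\|}{a^{1/2}},\qquad |Z'-1|\le\frac{\|y\|}{\max(a,|\im\zeta|)},\qquad |Z''|\le\frac{\|y\|}{|\im\zeta|^{2}} .
\end{equation}
Integration by parts shows that $Z-\zeta=O(|\zeta|^{-1})$ and $Z'-1=O(|\zeta|^{-2})$ there, and that $\im Z(\xi)=O(\xi^{-2})$. We call $y$ \emph{admissible} if $Z$ is bi-Lipschitz on $\overline{\C_-}$. By \eqref{Zest} this is an open condition, and it holds when $\|y\|<a$. The fluid domain is $\Omega=Z(\C_-)$.

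On the real line put $Y=\im Z$, $w=\overline{Z'}-1$, and $\theta=\arg Z'$. Then
\[
\hat Y(k)=\tfrac12y(|k|),\qquad \hat w(k)=ky(k)\mathbf 1_{k>0},\qquad \kappa=-\theta'/|Z'|,
\]
and we define $\CN$ by $e^{-i\theta}=1+\frac12(w-\bar w)+\CN$.

\medskip\noindent{\bf The vortices.}
Take distinct points $\zeta_j$ with $\im\zeta_j<-a$, real strengths $\gamma_j\ne0$, and set $r_j=\gamma_j/2\pi i$. Choose disjoint closed discs $D_j\subset\{\im\zeta<-a\}$ centered at the $\zeta_j$, and probability measures $\nu_j$ supported in their interiors. All these data are to be invariant under $\zeta\mapsto-\bar\zeta$. Define
\begin{align*}
\Psi&:=\im\zeta-\sum_j\frac{\gamma_j}{2\pi}\int\log\Big|\frac{\zeta-\zeta'}{\zeta-\bar\zeta'}\Big|\,d\nu_j(\zeta'),\\
U&:=2i\p_\zeta\Psi=1+\sum_jr_j\int\Big(\frac1{\zeta-\zeta'}-\frac1{\zeta-\bar\zeta'}\Big)d\nu_j(\zeta').
\end{align*}
The stream function $\psi=\Psi\circ Z^{-1}$ defines $\bu=(\p_2\psi,-\p_1\psi)$, and $(u_1-iu_2)\circ Z=U/Z'$. This field is divergence free and tangent to $\p\Omega$, and $\bu-\be_1=O(|x|^{-2})$. Since $U$ is real on $\R$, the dynamic condition is Bernoulli's equation
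\begin{equation}\label{bernoulli}
U^2/|Z'|^2+2gY+2\sigma\kappa=1\qquad\text{on }\R .
\end{equation}

Set
\begin{equation}\label{BF}
B_j:=\frac{Z'(\zeta_j)}{4\pi i\,r_j}\oint_{\p D_j}\frac{U^2}{Z'}\,d\zeta,\qquad
F(k):=-\frac1{2\pi}\sum_j\oint_{\p D_j}\frac{U^2}{Z'}\big(e^{-ik\zeta}-e^{-ik\zeta_j}\big)d\zeta .
\end{equation}
By symmetry $F$ is real, and mirror vortices have complex conjugate values of $B_j$. For point vortices, $\nu_j=\delta_{\zeta_j}$, computing residues gives
\begin{equation}\label{BFpoint}
B_j=\Big(U-\frac{r_j}{\zeta-\zeta_j}\Big)\Big|_{\zeta_j}-\frac{r_j}2\frac{Z''(\zeta_j)}{Z'(\zeta_j)},\qquad
F(k)=-k\sum_j\frac{r_j^2}{Z'(\zeta_j)}e^{-ik\zeta_j}.
\end{equation}
Condition \eqref{kirchhoff} says that $(u_1-iu_2)^2dz=(U^2/Z')\,d\zeta$ has no residue at $z_j=Z(\zeta_j)$. It is therefore equivalent to $B_j=0$.

\medskip\noindent{\bf The surface equation.}
Let $\CD(k):=k-g-\sigma k^2$, whose positive zeros are the roots of \eqref{dispersion}.

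\begin{lemma}\label{lem:babenko}
Suppose that $y$ is admissible, that $B_j=0$ for all $j$, and that
\begin{equation}\label{babenko}
\CD y=F+2g\,\widehat{Yw}+2\sigma k\,\widehat{\CN}\qquad\text{for }k>0 .
\end{equation}
Then \eqref{bernoulli} holds.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the left side of \eqref{bernoulli} minus $1$. Since $\kappa\overline{Z'}=-i(e^{-i\theta})'$,
\[
\mathcal B\,\overline{Z'}=(U^2/Z'-1)-w+2gY(1+w)-2i\sigma(e^{-i\theta})'\in L^2(\R).
\]
For $k>0$, closing the contour in $\C_-$ and using $B_j=0$ shows that the Fourier transform of $U^2/Z'-1$ is $F$. Hence the transform of $\mathcal B\overline{Z'}$ is
\[
F-ky+gy+2g\widehat{Yw}+\sigma k^2y+2\sigma k\widehat\CN=0\qquad(k>0).
\]
Thus $\mathcal B\overline{Z'}$ lies in the Hardy space $H^2(\C_-)$. As $Z'$ is bounded and holomorphic in $\C_-$, so does $\mathcal B|Z'|^2$. This function is real on $\R$, so it vanishes.
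\end{proof}

To treat all parameter values at once, we divide \eqref{babenko} by a weight $\varpi$ and put
\[
\varpi(k):=\frac{(g+k)(1+\sigma k)}{1+k},\qquad \CQ(y):=\frac{2g}{\varpi}\,\widehat{Yw}+\frac{2\sigma k}{\varpi}\,\widehat\CN .
\]
After cancelling common factors, the rational functions $g/\varpi$ and $\sigma k/\varpi$ are bounded on $[0,\infty)$, and $k/\varpi$ has no pole there. Also $(1+k)\varpi/\CD$ is bounded away from the positive zeros of $\CD$.

Fix a list $\CK$ of one or two positive numbers, possibly equal, that contains all positive zeros of $\CD$ with their multiplicities. Fix $\chi\in C_c^\infty(0,\infty)$ equal to $1$ on an open interval containing $\CK$. For a function $N$ of $k$, let $\CR N$ be the polynomial of degree less than the length of $\CK$ that interpolates $N$ at $\CK$, with multiplicity. Define
\[
TN:=\frac{\varpi}{\CD}\,(N-\chi\,\CR N).
\]
The following lemma is proved in Appendix \ref{app:surface}.

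\begin{lemma}\label{lem:surface}
Let $0<a\le1$, with $a=1$ if $\sigma>0$. There are constants $C,\ep_0>0$, independent of $a$, with these properties.
\begin{itemize}
\item[(i)] $\|TN\|\le C[N]_4$ for all $N\in W_a^4$.
\item[(ii)] $[\CQ(y)-\CQ(\tilde y)]_4\le Ca^{-1/2}(\|y\|+\|\tilde y\|)\|y-\tilde y\|$ whenever $\|y\|,\|\tilde y\|\le1/C$.
\item[(iii)] On the ball $[\Phi]_4<\ep_0a^{1/2}$ of $W_a^4$ there is a map $\CS$ into $X_a$, with $\CS(0)=0$ and Lipschitz constant $2C$, such that $y=\CS(\Phi)$ solves $y=T(\Phi+\CQ(y))$.
\end{itemize}
\end{lemma}

Thus $y=\CS(\Phi)$ solves \eqref{babenko} if $\Phi=F/\varpi$ and the \emph{radiation condition} $\CR(\Phi+\CQ(y))=0$ holds.

\medskip\noindent{\bf Reduction to finitely many equations.}
We treat the coefficients in \eqref{BFpoint} as further unknowns $A_j$. A \emph{configuration} is a family $(\zeta_j,r_j,A_j)$, with $\zeta_j,r_j$ as above and $A_j\in\C$, that is invariant under $(\zeta,r,A)\mapsto(-\bar\zeta,r,\bar A)$. It determines
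\[
\Phi:=-\frac k\varpi\sum_jA_je^{-ik\zeta_j},\qquad y:=\CS(\Phi),\qquad E_j:=\frac{A_jZ'(\zeta_j)}{r_j^2}-1,
\]
and, with $B_j$ as in \eqref{BFpoint}, the \emph{residual}
\begin{equation}\label{residual}
\mathcal E:=\big((E_j)_j,\ (B_j)_j,\ \CR(\Phi+\CQ(y))\big).
\end{equation}
The residual lies in the real vector space $\mathbb E$ of such triples in which mirror vortices have conjugate entries and the polynomial is real.

\begin{definition}\label{def:bracket}
A \emph{bracketing family} is a continuous family of configurations, indexed by $q$ in a compact box $\CP\subset\R^n$, such that:
\begin{itemize}
\item[(a)] $[\Phi(q)]_4<\ep_0a^{1/2}$ and $y(q)$ is admissible for every $q$;
\item[(b)] there are linear isomorphisms $\Lambda(q):\mathbb E\to\R^n$, continuous in $q$, such that the $i$th component of $\Lambda(q)\mathcal E(q)$ is negative on the lower $i$th face of $\CP$ and positive on the upper one, for every $i$.
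\end{itemize}
\end{definition}

Changing signs in $\Lambda$, it is enough in (b) to have opposite strict signs on opposite faces.

\begin{proposition}\label{prop:point}
Every bracketing family contains a configuration that gives a solitary wave of type {\rm(PtV)}.
\end{proposition}

\begin{proof}
By the Poincar\'e--Miranda theorem \cite{Mir}, $\mathcal E(q)=0$ for some $q$. Then $\Phi=F/\varpi$, the radiation condition holds, and all $B_j$ vanish. Lemma \ref{lem:babenko} gives \eqref{bernoulli}, and we take $p=\frac12-\frac12|\bu|^2-gx_2$.
\end{proof}

We can now state the theorems. Each wave below has the form just described. In particular its surface is an embedded real-analytic curve with height $O(x_1^{-2})$, and $\bu+c\be_1=O(|x|^{-2})$.

\begin{theorem}[Every speed]\label{thm:all}
Let $g\ge0$, $\sigma\ge0$, and $c\ne0$. There is a constant $C$ such that for every sufficiently small $\la>0$ there is a solitary wave of speed $c$ with six point vortices of strengths $O(\la)$. Its surface is the graph of an even function $\eta$ with
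\[
C^{-1}\la^2\le\|\eta\|_{L^\infty}\le\|\eta\|_{C^1}\le C\la^2 .
\]
\end{theorem}

For $h>0$, put $h_1=h$, $h_2=h+2$, and
\begin{equation}\label{Zstar}
Z_*(\zeta):=\zeta+\frac4{\zeta-ih_1}+\frac4{\zeta-ih_2}.
\end{equation}

\begin{theorem}[Overhanging gravity waves]\label{thm:over}
Let $\sigma=0<g$ and $c\neq0$, and measure lengths in units of $c^2/g$. Fix $h,\ep>0$. For every sufficiently small $\la>0$ there is a solitary wave of speed $c$ with six point vortices such that
\begin{equation}\label{close}
\sup_{\zeta\in\overline{\C_-}}\Big(|\la^{-1}Z(\la\zeta)-Z_*(\zeta)|+|Z'(\la\zeta)-Z_*'(\zeta)|\Big)<\ep .
\end{equation}
If $h\le1/2$ and $\ep\le2/5$, its surface overhangs.
\end{theorem}

\begin{theorem}[Smooth vorticity]\label{thm:smooth}
Fix a sufficiently small $\la$ in Theorem \ref{thm:all} or \ref{thm:over}. For every sufficiently small $\delta>0$, the conclusion of that theorem also holds for a wave of type {\rm(Sm)} whose vorticity is supported in six disjoint sets of diameter $O(\delta)$. For this wave $\bu+c\be_1\in L^2(\Omega)$.
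\end{theorem}

\begin{remark}
As $h\to0$, the curve $\frac h2Z_*(\R)$ tends to the union of the real axis and the unit circle centered at $i$. Theorem \ref{thm:over} therefore includes waves shaped like a disc joined to the half-plane by a thin neck.
\end{remark}

\begin{remark}\label{rem:c0}
Suppose that $c=0$ and $(g,\sigma)\ne(0,0)$. Consider a wave of type (Sm) or (PtV) whose surface is a graph, with $\eta,\kappa\to0$ and $\bu=O(|x|^{-2})$. The integral of $(u_1-iu_2)^2dz$ around the vorticity vanishes. In case (PtV) this is \eqref{kirchhoff}. In case (Sm) it follows from \eqref{force} below, because $\omega\nabla\psi=-\nabla(p+\frac12|\bu|^2+gx_2)$ is the gradient of a function that is constant outside a compact set. Moving the contour to the surface gives $\int_{\p\Omega}|\bu|^2\,d\bar z=0$, so $\bu=0$ there. Then $g\eta+\sigma\kappa=0$, and the maximum principle gives $\eta\equiv0$. So the range of $c$ in Theorem \ref{thm:all} is optimal.
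\end{remark}

\section{Small amplitude waves with point vortices}\label{sec:small}

\subsection{Vortex pairs}
Let a center $\zeta_*$ and a mass $m>0$ range over compact sets, with $\im\zeta_*\le-\max(1,2a)$. A \emph{pair} consists of the two vortices given by
\begin{equation}\label{pair}
\begin{gathered}
\ell=i\la\sqrt m\,(1+i\la s_2),\qquad \zeta_1=\zeta_*+\ell/2,\qquad \zeta_2=\zeta_*-\ell/2,\\
r_1=i\la\sqrt m\,(1+\la s_1),\qquad r_2=-r_1+i\la^3s_3,\qquad A_j=r_j^2(1+\la\tau_j).
\end{gathered}
\end{equation}
The \emph{internal parameters} $s_1,s_2,s_3,\re\tau_j,\im\tau_j$ range over $[-1,1]$. A pair off the imaginary axis is always accompanied by its mirror image. For a pair on the axis we set $s_2=\im\tau_j=0$.

Taylor expansion shows that a pair contributes
\begin{equation}\label{pairPhi}
2m\la^2\frac k\varpi e^{-ik\zeta_*}+O(\la^3)
\end{equation}
to $\Phi$, with the error measured in $[\,\cdot\,]_4$. At a fixed distance from $\zeta_*$ and $\bar\zeta_*$ respectively, the pair and its image in the real axis contribute to $U$ the terms
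\begin{equation}\label{pairU}
-\frac{m\la^2}{(\zeta-\zeta_*)^2}+O(\la^3)\qquad\text{and}\qquad-\frac{m\la^2}{(\zeta-\bar\zeta_*)^2}+O(\la^3).
\end{equation}

\begin{lemma}\label{lem:pair}
Write $U=1+\frac{r_1}{\zeta-\zeta_1}+\frac{r_2}{\zeta-\zeta_2}+V$. Suppose that $V$ and $Z'-1$ are holomorphic and $O(\la^2)$ on a disc of fixed radius about $\zeta_*$. Then, with errors $O(\la)$,
\begin{equation}\label{internal}
\frac{E_j}{\la}=\tau_j,\qquad -\frac{\re B_2}{\la}=s_1,\qquad \frac{\im B_2}{\la}=s_2,\qquad \frac{\im[\ell(B_1-B_2)]}{\la^3}=s_3,
\end{equation}
and
\begin{equation}\label{H}
H:=-\frac{\re[\ell(B_1-B_2)]}{m\la^4}=\la^{-2}\re\,(V'-Z'')(\zeta_*)+O(\la).
\end{equation}
\end{lemma}

\begin{proof}
The claim for $E_j$ is immediate. By \eqref{BFpoint},
\[
B_1=1+\frac{r_2}\ell+V(\zeta_1)-\frac{r_1}2\frac{Z''}{Z'}(\zeta_1),\qquad
B_2=1-\frac{r_1}\ell+V(\zeta_2)-\frac{r_2}2\frac{Z''}{Z'}(\zeta_2).
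\]
Hence $B_2=-\la s_1+i\la s_2+O(\la^2)$. Next, $r_1=\ell+O(\la^2)$, $r_2=-\ell+O(\la^2)$, and $\ell^2=-m\la^2+O(\la^3)$. By Cauchy's estimates,
\[
\ell(B_1-B_2)=r_1+r_2+\ell^2(V'-Z'')(\zeta_*)+O(\la^5)=i\la^3s_3-m\la^2(V'-Z'')(\zeta_*)+O(\la^5).
\]
Take real and imaginary parts.
\end{proof}

The left sides of \eqref{internal}, together with $H$, are linear coordinates for $(E_1,E_2,B_1,B_2)$. For small $\la$, those in \eqref{internal} have the signs required by Definition \ref{def:bracket} on the faces belonging to the internal parameters. For a pair on the axis, $E_j$ and $B_j$ are real and $\ell$ is imaginary, so $\im E_j$, $\im B_2$, and $H$ vanish identically and are omitted. Only two things remain to be arranged: the radiation condition, and the vanishing of the horizontal force $H$ on pairs off the axis.

\subsection{Three pairs in equilibrium}
Take $a=1$ and a list $\CK=(k_1,k_2)$ with $0<k_1\le k_2$. If $\CD$ has fewer than two positive zeros, the list is padded arbitrarily. We place pairs of mass $1$ at $\zeta_\pm=\pm L-id$ and a pair of mass $m$ at $\zeta_0=-i(d-t)$. When $d$ is large, the radiation and the horizontal force are governed by
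\[
S(k):=me^{kt}+2\cos kL,\qquad
H_0:=\re\Big(\frac2{(2L)^3}+\frac{2m}{(L-it)^3}\Big)=\frac1{4L^3}+\frac{2mL(L^2-3t^2)}{(L^2+t^2)^3}.
\]

\begin{lemma}\label{lem:three}
There are $0<L_1<L_2$, $\rho_0>0$, and continuous functions $m>0$ and $t$ of $(L,\rho_1,\rho_2)\in[L_1,L_2]\times[-\rho_0,\rho_0]^2$ such that
\[
\CR S=\rho_1+\rho_2(k-k_1),\qquad H_0>0\ \text{ when }L=L_1,\qquad H_0<0\ \text{ when }L=L_2 .
\]
\end{lemma}

\begin{proof}
Let $n$ be the least integer with $nk_1/(k_1+k_2)>1/4$. Since $k_1/(k_1+k_2)\le1/2$, this quantity is at most $1/2$. Put
\[
L_1=\frac{2\pi n}{k_1+k_2},\qquad L_*=\frac{2\pi n-\pi/2}{k_2}.
\]
Then $k_1L_1\in(\pi/2,\pi]$ and $k_2L_1=2\pi n-k_1L_1$, so $k_2(L_*-L_1)=k_1L_1-\pi/2\in(0,\pi/2]$. It follows that $k_1L_*\le3\pi/2$, with strict inequality if $k_1<k_2$. Thus $\cos k_1L$ and $\cos k_2L$ are both negative on $[L_1,L_*)$, and they are equal at $L_1$.

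For such $L$, the equation $\CR S=0$ is solved by
\[
t=\begin{cases}\dfrac1{k_2-k_1}\log\dfrac{\cos k_2L}{\cos k_1L},&k_1<k_2,\\[2mm] -L\tan k_1L,&k_1=k_2,\end{cases}\qquad\quad m=-2e^{-k_1t}\cos k_1L>0 .
\]
At $L=L_1$ we have $t=0$ (if $k_1=k_2$, then $k_1L_1=\pi$), and so $H_0>0$. As $L\uparrow L_*$ we have $t\to-\infty$, and in both cases $m\ge C^{-1}e^{k_1|t|}/|t|$. Hence $H_0\to-\infty$. Choose $L_2<L_*$ at which $H_0<0$.

The derivative of $(m,t)\mapsto\CR(me^{kt})$ is invertible, because a nonzero function $(\dot m+m\dot tk)e^{kt}$ cannot have two zeros, counted with multiplicity. The implicit function theorem along the compact interval $[L_1,L_2]$ now gives the claim for small $\rho_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Use the three pairs above, with $m,t$ from Lemma \ref{lem:three} and a depth $d\ge2+\max|t|$ to be fixed. The box $\CP$ consists of $(L,\rho_1,\rho_2)$ and the internal parameters of the pairs at $\zeta_+$ and $\zeta_0$. Below, errors in powers of $\la$ are uniform on $\CP$ but may depend on $d$.

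By \eqref{pairPhi} and Lemma \ref{lem:surface},
\begin{equation}\label{yexp}
\Phi+\CQ(y)=\la^2\Phi_0+O(\la^3),\qquad y=\la^2T\Phi_0+O(\la^3),\qquad \Phi_0:=\frac{2k}\varpi e^{-kd}S,
\end{equation}
in $W_1^4$ and $X_1$ respectively, and $[\Phi]_4=O(\la^2)$. So Definition \ref{def:bracket}(a) holds for small $\la$. By \eqref{Zest} and \eqref{pairU}, Lemma \ref{lem:pair} applies to each pair. This gives the required signs for the internal parameters.

The factor $2ke^{-kd}/\varpi$ does not vanish on $\CK$, so $\CR\Phi_0$ is the image of $\CR S$ under a fixed invertible linear map. Hence $\CR(\Phi+\CQ(y))$ has linear coordinates $\rho_1+O(\la)$ and $\rho_2+O(\la)$. This gives the signs for $\rho_1$ and $\rho_2$.

It remains to examine $H$ for the pair at $\zeta_+$. By \eqref{pairU}, the other two pairs contribute $H_0+O(\la)$ to $\la^{-2}\re V'(\zeta_+)$. The three images contribute $O(d^{-3})+O(\la)$. Moreover $\sup_k|T\Phi_0|$ is bounded independently of $d$. Indeed, $|\Phi_0|\le C(1+k)$ everywhere, and $\Phi_0\to0$ in $C^2$ on the support of $\chi$ as $d\to\infty$. Therefore
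\[
\la^{-2}|Z''(\zeta_+)|\le\int_0^\infty k^2|T\Phi_0|e^{-kd}\,dk+O(\la)=O(d^{-3})+O(\la).
\]
So $H=H_0+O(d^{-3})+O(\la)$. Fix $d$ large and then take $\la$ small. Then $H$ has opposite signs on the faces $L=L_1$ and $L=L_2$. The family is bracketing, and Proposition \ref{prop:point} gives the wave.

By \eqref{Zest} and \eqref{yexp}, the surface is a graph with $\|\eta\|_{C^1}=O(\la^2)$ for every $q\in\CP$. The function $T\Phi_0$ is nonzero, because $\Phi_0$ does not have compact support, and it depends continuously on $(L,\rho_1,\rho_2)$. Its cosine transform is therefore bounded below in $L^\infty$, uniformly on $\CP$. This gives $\|\eta\|_{L^\infty}\ge C^{-1}\la^2$.
\end{proof}

\section{Waves with smooth vortex cores}\label{sec:smooth}

We show that any bracketing family also yields smooth solutions. No nondegeneracy of the point vortex wave is needed.

\subsection{The core problem}
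Let $\Gamma=\frac1{2\pi}\log|\cdot|$ and $\mathbb B=\{|x|\le2\}$. Fix a smooth, radial, nonincreasing function $\mu^*\ge0$ with integral $1$ that is constant for $|x|\le9/10$ and zero for $|x|\ge1$. The potential $\phi^*=\Gamma*\mu^*$ has positive radial derivative for $x\neq0$, and equals $\Gamma$ for $|x|\ge1$. Hence $\mu^*=f(\phi^*)$ for some $f\in C^\infty(\R)$ with $f\ge0$ and $f=0$ on $[0,\infty)$. We extend functions on $\mathbb B$ by zero. The next lemma is proved in Appendix \ref{app:core}.

\begin{lemma}\label{lem:core}
For $(J,K)$ near $(1,0)$ in $C(\mathbb B)^2$, there are unique $\mu\in C(\mathbb B)$ near $\mu^*$ and a small affine function $\beta(x)=\beta_0+\beta'\cdot x$ such that
\begin{equation}\label{core}
\mu=Jf(\Gamma*\mu+K+\beta),\qquad\int\mu\,dx=1,\qquad\int x\mu\,dx=0 .
\end{equation}
They depend continuously on $(J,K)$, and the argument of $f$ is positive for $3/2\le|x|\le2$.
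\end{lemma}

\subsection{Coupling to the surface}

\begin{proposition}\label{prop:smooth}
Let a bracketing family and $\ep>0$ be given. For every sufficiently small $\delta>0$ there are $q\in\CP$ and a solitary wave of type {\rm(Sm)} with $\|y-y(q)\|\le\ep$. Its vorticity is supported in the sets $Z(\zeta_j+\delta\mathbb B)$ and has integral $\gamma_j$ over the $j$th set.
\end{proposition}

\begin{proof}
Choose the discs $D_j$ with a common radius independent of $q$, and take $\delta$ much smaller than this radius. Let $\mathcal M$ be the set of families $\mu=(\mu_j)$ of nonnegative functions in $C(\mathbb B)$ that have integral $1$ and respect the mirror symmetry. Let $\nu_j$ be the image of $\mu_j\,dx$ under $x\mapsto\zeta_j+\delta x$. We look for a fixed point in the closed convex set
\[
\mathscr C:=\CP\times\{\Phi_1\in W_a^4:[\Phi_1]_4\le\ep_1\}\times\mathcal M .
\]
Given $(q,\Phi_1,\mu)\in\mathscr C$, put $y=\CS(\Phi(q)+\Phi_1)$. For small $\ep_1$, this is defined, admissible, and within $\ep$ of $y(q)$. Form $\Psi,U,F,B_j$ from $y$ and the measures $\nu_j$. Let $U^0,F^0,B_j^0$ be the corresponding quantities for the same $y$ and the measures $\delta_{\zeta_j}$. Uniformly on $\mathscr C$, we have $U-U^0=O(\delta)$ in a fixed neighborhood of the circles $\p D_j$, and so $B_j-B_j^0=O(\delta)$.

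\emph{Step 1: the map.} First set
\[
\Phi_1^{+}:=\frac{F-F^0}{\varpi}=-\frac1{2\pi}\sum_j\oint_{\p D_j}\frac{U^2-(U^0)^2}{Z'}\;\frac{e^{-ik\zeta}-e^{-ik\zeta_j}}{\varpi(k)}\,d\zeta .
\]
The last quotient equals $-i(k/\varpi)\int_{\zeta_j}^\zeta e^{-ik\zeta'}d\zeta'$. It is a continuous function of $(\zeta,\zeta_j)$ with values in the complexification of $W_a^4$. Hence $[\Phi_1^+]_4=O(\delta)$. By the Arzel\`a--Ascoli theorem, applied to the first quotient, $\Phi_1^+$ ranges in a compact set.

Next, $\Psi_j:=\Psi+\gamma_j\Gamma*\nu_j$ is harmonic and uniformly bounded in $D_j$. Put
\[
J_j(x):=\Big|\frac{Z'(\zeta_j+\delta x)}{Z'(\zeta_j)}\Big|^2,\qquad K_j(x):=-\frac{\Psi_j(\zeta_j+\delta x)-\Psi_j(\zeta_j)}{\gamma_j}.
\]
Then $(J_j-1,K_j)=O(\delta)$ in $C^1(\mathbb B)$. Let $(\mu_j^+,\beta_j)$ be the solution of \eqref{core} with these data. By uniqueness, $\mu^+$ respects the symmetry, so $\mu^+\in\mathcal M$. It ranges in a compact set, because bounded sets of $C^1(\mathbb B)$ are precompact in $C(\mathbb B)$.

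Finally, put
\[
\Theta:=\Lambda(q)\big((E_j),(B_j),\CR(\Phi(q)+\Phi_1+\CQ(y))\big),
\]
and let $q^+$ be the point of $\CP$ nearest to $q-\Theta$. If $\ep_1$ and $\delta$ are small, $\Theta$ is uniformly close to $\Lambda(q)\mathcal E(q)$. It then has the signs in Definition \ref{def:bracket}(b).

Fix such an $\ep_1$, and take $\delta$ so small that $[\Phi_1^+]_4\le\ep_1$. The map $(q,\Phi_1,\mu)\mapsto(q^+,\Phi_1^+,\mu^+)$ sends $\mathscr C$ continuously into a compact subset of itself. By Schauder's theorem it has a fixed point. The sign conditions prevent $q$ from lying on a face of $\CP$, so $\Theta=0$. Thus $E_j=B_j=0$, and
\[
\Phi(q)+\Phi_1=\frac{F^0}\varpi+\frac{F-F^0}\varpi=\frac F\varpi .
\]
The radiation condition holds as well, so Lemma \ref{lem:babenko} gives \eqref{bernoulli}.

\emph{Step 2: the Euler equations in the cores.} Each $\mu_j$ solves \eqref{core} with smooth data and vanishes near $\p\mathbb B$. By elliptic regularity it is smooth. On $\Omega_j:=Z(\zeta_j+\delta\mathbb B)$, regard $x$ as a function of $z=Z(\zeta_j+\delta x)$. The vorticity $\omega=-\Delta\psi$ there is
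\begin{equation}\label{omega}
\omega=\frac{\gamma_j}{\delta^2|Z'(\zeta_j)|^2}f(\Xi_j),\qquad \Xi_j:=\Gamma*\mu_j+K_j+\beta_j=-\frac\psi{\gamma_j}+\beta_j'\cdot x+\text{const}.
\end{equation}
We claim that $\beta_j'=0$. Since $\p_{\bar z}(u_1-iu_2)=-\frac i2\omega$ and $u_1-iu_2=2i\p_z\psi$, Stokes' theorem gives
\begin{equation}\label{force}
\oint_{\p\Omega_j}(u_1-iu_2)^2\,dz=4i\int_{\Omega_j}\omega\,\p_z\psi\,dA .
\end{equation}
The left side vanishes because $B_j=0$. Also $\int_{\Omega_j}\omega\,\p_z\Xi_j\,dA=0$, because $\int_0^{\Xi_j}f$ vanishes near $\p\Omega_j$. Identify $\beta_j'$ with a complex number. Then \eqref{omega} gives
\[
0=\int_{\Omega_j}\omega\,\p_z(\beta_j'\cdot x)\,dA=\frac{\gamma_j\overline{\beta_j'}}{2\delta}\int_{\mathbb B}\frac{\mu_j(x)}{Z'(\zeta_j+\delta x)}\,dx .
\]
The last integral is $1/Z'(\zeta_j)+O(\delta)\ne0$, which proves the claim.

So $\omega$ is a function of $\psi$ on $\Omega_j$. Consequently $\omega\nabla\psi=\nabla P$, where $P\in C_c^\infty(\Omega)$ is a constant multiple of $\int_0^{\Xi_j}f$ on each $\Omega_j$ and is zero elsewhere. Since $(\bu\cdot\nabla)\bu=\frac12\nabla|\bu|^2+\omega\nabla\psi$, equations \eqref{euler} and \eqref{bc} hold with $p=\frac12-\frac12|\bu|^2-gx_2-P$.
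\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Apply Proposition \ref{prop:smooth} to the bracketing family of Section \ref{sec:small}, or to the one in Section \ref{sec:over} below. In both cases the stated estimates on the surface hold for every $y(q)$, $q\in\CP$. By \eqref{Zest} they persist under a sufficiently small change of $y$. The field $\bu-\be_1$ is smooth and $O(|x|^{-2})$, so it is square integrable.
\end{proof}

\section{Overhanging gravity waves}\label{sec:over}

In this section $g=1$ and $\sigma=0$. Thus $\varpi=1$ and $\CD=k-1$. We take $\CK=(1)$, so that $\CR N=N(1)$, and we have
\[
\CQ(y)(k)=\int_0^\infty t\,y(t)\,y(|k-t|)\,dt .
\]

\subsection{The zero-gravity wave}
We claim no novelty for the exact solution \eqref{Zstar} (see \cite{Cro}), but we verify what we need directly. For a rational function $G$, write $G^\#(\zeta)=\overline{G(\bar\zeta)}$. For $\alpha\in\R^2$ and $\tilde r\in(i\R)^2$, put
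\[
Z_\alpha=\zeta+\sum_{j=1}^2\frac{\alpha_j}{\zeta-ih_j},\qquad U_{\tilde r}=1+\sum_{j=1}^2\tilde r_j\Big(\frac1{\zeta+ih_j}-\frac1{\zeta-ih_j}\Big).
\]
The map $Z_\alpha$ has the form \eqref{Z} with $y_\alpha(k)=\sum_j\alpha_je^{-h_jk}$, and $Z_*=Z_{\alpha_*}$ for $\alpha_*=(4,4)$. Let $\mathcal I(\alpha,\tilde r)\in\R^4$ consist of the numbers $E_j,B_j$ computed from $Z_\alpha$ and $U_{\tilde r}$, for vortices at $-ih_j$ with $A_j=-\alpha_j$.

\begin{lemma}\label{lem:exact}
The map $Z_*$ is bi-Lipschitz on $\overline{\C_-}$. There is $\tilde r_*$, with nonzero entries, such that $\mathcal I(\alpha_*,\tilde r_*)=0$ and $D\mathcal I(\alpha_*,\tilde r_*)$ is invertible. Both $U_{\tilde r_*}$ and $Z_*'$ equal $1-8\zeta^{-2}+O(\zeta^{-3})$ at infinity.
\end{lemma}

\begin{proof}
With $s=\zeta-i(h+1)$, we compute
\[
Z_*'=1-\frac4{(s+i)^2}-\frac4{(s-i)^2}=R^2,\qquad R:=\frac{s^2-3}{s^2+1}.
\]
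The zeros and poles of $R$ lie in the upper half-plane. On $\R$, the real part of $Z_*$ has the sign of $\xi$, and the imaginary part is strictly decreasing in $|\xi|$. So $Z_*$ is injective on $\R$. Since $Z_*-\zeta\to0$, the argument principle shows that it is injective on $\overline{\C_-}$. As $Z_*'$ does not vanish there and tends to $1$, the map is bi-Lipschitz.

The function $RR^\#$ is even, real on $\R$, and tends to $1$. Its poles are simple and are exactly the points $\pm ih_j$. It therefore equals $U_*:=U_{\tilde r_*}$ for some $\tilde r_*$ with nonzero entries. The expansions at infinity follow from $R=1-4\zeta^{-2}+O(\zeta^{-3})$.

In general, the principal part of $U_{\tilde r}^2/Z_\alpha'-(Z_\alpha')^\#$ at $-ih_j$ is
\begin{equation}\label{principal}
\frac1{Z_\alpha'(-ih_j)}\Big(-\frac{\tilde r_j^2E_j}{(\zeta+ih_j)^2}+\frac{2\tilde r_jB_j}{\zeta+ih_j}\Big).
\end{equation}
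Since $U_*^2/Z_*'=(R^\#)^2=(Z_*')^\#$, we get $\mathcal I(\alpha_*,\tilde r_*)=0$.

Let $(\dot\alpha,\dot r)$ lie in the kernel of $D\mathcal I(\alpha_*,\tilde r_*)$, and denote the corresponding variations by dots. By \eqref{principal}, the variation of $U_{\tilde r}^2-Z_\alpha'(Z_\alpha')^\#$ has no pole in $\overline{\C_-}$. It is rational, real on $\R$, and zero at infinity, so it vanishes:
\[
2U_*\dot U=\dot Z'\,(Z_*')^\#+Z_*'\,(\dot Z')^\# .
\]
At the point $s=\sqrt3$ we have $U_*=Z_*'=0$ and $(Z_*')^\#\neq0$. So $\dot Z'=0$ there, which means $\dot\alpha_1e^{-i\pi/3}+\dot\alpha_2e^{i\pi/3}=0$. Since $\dot\alpha$ is real, $\dot\alpha=0$. Then $\dot U=0$, and so $\dot r=0$.
\end{proof}

\subsection{The configuration and its surface}
By Lemma \ref{lem:exact}, for small $\rho_0$ we may use $\iota=\mathcal I(\alpha,\tilde r)\in[-\rho_0,\rho_0]^4$ as coordinates for $(\alpha,\tilde r)$ near $(\alpha_*,\tilde r_*)$. Put
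\[
n:=y_\alpha+\CQ(y_\alpha),\qquad M:=n(0)=\alpha_1+\alpha_2+\int_0^\infty t\,y_\alpha^2\,dt>0 .
\]
Evaluating the integral that defines $\CQ(y_\alpha)$ shows that $n$ is a linear combination of the functions $k^le^{-h_jk}$ with $0\le l\le2$.

Take $a=\la h/2$. The configuration consists of two \emph{inner} vortices,
\[
(\zeta_j,r_j,A_j)=(-i\la h_j,\ \la\tilde r_j,\ -\la^2\alpha_j),\qquad j=1,2,
\]
and two \emph{outer} pairs \eqref{pair}, with centers and mass
\[
\zeta_\pm=\pm\pi-id,\qquad m=\tfrac14(M-\rho)e^d .
\]
The box $\CP$ consists of $\iota$, the internal parameters of the pair at $\zeta_+$, $\rho\in[-\rho_0,\rho_0]$, and $d\in[1,d_1]$. We will choose first $d_1$, then $\rho_0$, and finally $\la$. Let
\[
y_0(k):=\la^2y_\alpha(\la k),\qquad N_*(k):=M+4mke^{-kd}\cos\pi k .
\]
The conformal map belonging to $y_0$ is $\la Z_\alpha(\zeta/\la)$. Note that $N_*(1)=\rho$.

\begin{lemma}\label{lem:twoscale}
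For small $\la$ we have $[\Phi]_4<\ep_0a^{1/2}$. Uniformly on $\CP$, the function $y_1:=y-y_0$ satisfies
\[
\|y_1\|=O(\la^2),\qquad \sup_k|\la^{-2}y_1-TN_*|=O(\la^{1/2}),
\]
and $\la^{-2}\CR(\Phi+\CQ(y))=\rho+O(\la^{1/2})$.
\end{lemma}

\begin{proof}
By \eqref{pairPhi}, $\Phi=ky_0+\Phi_{\rm out}$, where $\Phi_{\rm out}=4m\la^2ke^{-kd}\cos\pi k+O(\la^3)$ in $W_a^4$. If $u$ is a linear combination of functions $k^le^{-h_jk}$, a change of variables gives $[u(\la\,\cdot)]_4=O(1)$. This is where the omission of $j=0$ from the norm matters. Hence $[ky_0]_4$, $\|y_0\|$, and $[\Phi]_4$ are $O(\la)$. Since $\la=o(a^{1/2})$, Lemma \ref{lem:surface} applies and gives $\|y\|=O(\la)$.

We have $T((k-1)y_0)=y_0$ and $y_0+\CQ(y_0)=\la^2n(\la k)$. Therefore $y_1=TN$, where
\[
N:=\Phi+\CQ(y)-(k-1)y_0=\la^2n(\la k)+\Phi_{\rm out}+\big(\CQ(y)-\CQ(y_0)\big).
\]
By Lemma \ref{lem:surface}(ii), the last term is $O(\la^{1/2}\|y_1\|)$ in $W_a^4$. The first two are $O(\la^2)$. Hence $\|y_1\|=O(\la^2)$, and
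\[
\la^{-2}N=N_*+\big(n(\la k)-M\big)+O(\la^{1/2}),
\]
with the error in $W_a^4$. The function $n(\la k)-M$ vanishes at $0$ and has derivative $O(\la)$. Its value at $1$ is thus $O(\la)$, and $T$ maps it to a function that is uniformly $O(\la)$. Since $\CR(\Phi+\CQ(y))=N(1)$, the remaining claims follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:over}}
Write $Z(\zeta)=\la Z_\alpha(\zeta/\la)+Z_1(\zeta)$, where $Z_1=i\int_0^\infty y_1e^{-ik\zeta}dk$. By \eqref{Zest} and Lemma \ref{lem:twoscale},
\[
Z_1=O(\la^{3/2}),\qquad Z_1'=O(\la)\qquad\text{on }\overline{\C_-}.
\]
For small $\rho_0$ and $\la$, this gives \eqref{close} for every $q\in\CP$. Since $Z_*$ is bi-Lipschitz, it also shows that $y$ is admissible. We now check the signs in Definition \ref{def:bracket}(b).

\emph{The inner vortices.} At these points $Z_1'=O(\la)$ and $r_jZ_1''=O(\la)$, by \eqref{Zest}, and the outer pairs contribute $O(\la^2)$ to $U$. The quantities $E_j$ and $B_j$ are invariant under dilation. The residuals of the inner vortices are therefore $\iota+O(\la)$, which gives the signs for $\iota$.

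\emph{The radiation condition.} Lemma \ref{lem:twoscale} gives the signs for $\rho$.

\emph{The outer pairs.} Near $\zeta_+$, the inner vortices and their images contribute
\[
\la^2b\,\zeta^{-2}+O(\la^3),\qquad b:=-2i\sum_j\tilde r_jh_j,
\]
to $V$. Also $Z_\alpha'(\zeta/\la)=1-\la^2(\alpha_1+\alpha_2)\zeta^{-2}+O(\la^3)$ and $Z_1'=O(\la^2)$ there. So Lemma \ref{lem:pair} applies and gives the signs for the internal parameters.

It remains to find a change of sign of $H$ in $d$. By \eqref{pairU}, the images of the two outer pairs contribute
\[
2m\la^2\int_0^\infty ke^{-kd}\cos(\pi k)\,e^{-ik\zeta}\,dk+O(\la^3)
\]
to $V$. Since $\re(ie^{-ik\zeta_+})=e^{-kd}\sin\pi k$, formula \eqref{H} and Lemma \ref{lem:twoscale} show that $H$ converges uniformly on $\CP$, as $\la\to0$, to the continuous function
\[
H_*(\iota,\rho,d)=\frac m{4\pi^3}-\re\frac{2(b+\alpha_1+\alpha_2)}{\zeta_+^3}+\int_0^\infty k^2\big(TN_*-2me^{-kd}\cos\pi k\big)e^{-kd}\sin\pi k\,dk .
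\]
At $\iota=0$, Lemma \ref{lem:exact} gives $b=-8=-(\alpha_1+\alpha_2)$. At $\rho=0$ we have $M=4me^{-d}$ and $TN_*=N_*/(k-1)$. Hence
\begin{equation}\label{Hstar}
\frac{H_*(0,0,d)}m=\frac1{4\pi^3}+\int_0^\infty\frac{k^2}{k-1}\Big(4e^{-d}e^{-kd}\sin\pi k+(k+1)e^{-2kd}\sin2\pi k\Big)dk .
\end{equation}
The integral tends to $0$ as $d\to\infty$. Fix $d_1>1$ at which \eqref{Hstar} is positive.

To find the sign at $d=1$, rotate the contour to the positive imaginary axis, taking half the residue at $k=1$. For the two terms of \eqref{Hstar}, which have $\varsigma=\pi$ and $\varsigma=2\pi$, this gives
\[
\int_0^\infty\frac{\phi(k)\sin\varsigma k}{k-1}\,dk=\pi\phi(1)\cos\varsigma+\re\int_0^\infty\frac{\phi(it)e^{-\varsigma t}}{it-1}\,dt .
\]
For $\phi=4e^{-d}k^2e^{-kd}$ and $\varsigma=\pi$, the first term is $-4\pi e^{-2d}$ and the second is at most $8e^{-d}/\pi^3$. For $\phi=k^2(k+1)e^{-2kd}$ and $\varsigma=2\pi$, the first is $2\pi e^{-2d}$ and the second is at most $1/(4\pi^3)$. Thus
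\[
\frac{H_*(0,0,1)}m\le-2\pi e^{-2}+\frac{8e^{-1}+1/2}{\pi^3}<-0.85+0.12<0 .
\]
By continuity, for small $\rho_0$ and then small $\la$, $H$ is negative on the face $d=1$ and positive on the face $d=d_1$. The family is bracketing, and Proposition \ref{prop:point} gives the wave.

Finally, let $h\le1/2$. The function $(u-1)/(u+1)^2$ is at most $-12/25$ on $[0,1/4]$ and at most $1/8$ on $[0,\infty)$. Therefore
\[
\re Z_*'(1)=1+\sum_{j=1}^2\frac{4(h_j^2-1)}{(h_j^2+1)^2}\le1-\frac{48}{25}+\frac12<-\frac25 .
\]
If $\ep\le2/5$, then \eqref{close} gives $\re Z'(\la)<0$, while $\re Z'\to1$ at infinity. The horizontal coordinate is not monotone along the surface, so the surface overhangs. \qed

\appendix

\section{Estimates for the surface equation}\label{app:surface}

We prove Lemma \ref{lem:surface}. All constants are independent of $a\in(0,1]$.

\medskip\noindent{\bf Multipliers.}
Let $\mathsf m$ be bounded on $[0,\infty)$, with derivatives of orders $1$ to $n$ in $L^1\cap L^\infty$. Then $[\mathsf mu]_n\le C[u]_n$. Indeed, the terms $\mathsf m^{(j)}u$ in the Leibniz formula are controlled by $\|\mathsf m^{(j)}\|_{L^1}$ and \eqref{basic}, and all other terms contain a derivative of $u$. This applies to any rational function bounded on $[0,\infty)$. In particular $[y]_2+[ky]_2\le C\|y\|$.

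\medskip\noindent{\bf Division.}
Let $I$ be an open interval containing $\CK$ on which $\chi=1$, and let $\chi_0\in C_c^\infty(I)$ equal $1$ near $\CK$. By \eqref{basic}, the coefficients of $\CR N$ are bounded by $C[N]_4$. Since $(1-\chi_0)(1+k)\varpi/\CD$ is a multiplier, $\|(1-\chi_0)TN\|\le C[N]_4$.

Let $l\in\{1,2\}$ be the length of $\CK$. On $I$, the function $TN$ is a fixed smooth function times the divided difference
\[
\frac{N-\CR N}{\prod_i(k-k_i)}=\int_{\Sigma}N^{(l)}\Big(t_0k+\sum_{i=1}^lt_ik_i\Big)\,dt,
\]
where $\Sigma$ is the simplex $t_i\ge0$, $\sum_{i=0}^lt_i=1$. For $j=1,2$, the $j$th derivative of the integrand in $k$ has $L^1(I)$ norm at most $t_0^{j-1}\|N^{(l+j)}\|_{L^1(I)}$, and $l+j\le4$. For $j=0$ we use \eqref{basic}. Hence $\|\chi_0TN\|\le C[N]_4$, which proves (i).

\medskip\noindent{\bf Products.}
Let $\mathcal A$ be the space of continuous functions $u$ on $\R$ such that both $u(\cdot)$ and $u(-\,\cdot)$ belong to $W_a^2$ on $[0,\infty)$. Write $[u]$ for the sum of the two norms, and put $|u|_0=\int e^{a|k|}|u|\,dk$. For $u\in\mathcal A$, the distribution $u'$ is a function, and $u''$ is a function plus a multiple of $\delta_0$. Both have total variation at most $C[u]$ with respect to the weight $e^{a|k|}$.

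The first four derivatives of $u*v$ are
\[
u'*v,\qquad u'*v',\qquad u''*v',\qquad u''*v''.
\]
They are all functions, apart from a multiple of $\delta_0$ in the last one. The weight is submultiplicative, so on each half-line
\begin{equation}\label{conv}
[u*v]_4\le C[u]\,(|v|_0+[v]).
\end{equation}
Now $\hat w,\hat Y\in\mathcal A$, with $[\hat w]+[\hat Y]\le C\|y\|$, and $|\hat Y|_0\le a^{-1/2}\|y\|$ by \eqref{L1}. Since $g/\varpi$ is a multiplier, bilinearity gives (ii) for the first term of $\CQ$.

The second term occurs only if $\sigma>0$, and then $a=1$. In that case $|v|_0\le[v]$, so by \eqref{conv} $\mathcal A$ is a Banach algebra under convolution, after rescaling the norm. For $|w|<1$,
\[
\CN=(1+w)^{1/2}(1+\bar w)^{-1/2}-1-\tfrac12(w-\bar w)=\sum_{i+j\ge2}c_{ij}w^i\bar w^j,
\]
with real coefficients $|c_{ij}|\le1$. The transforms of $w$ and $\bar w$ lie in $\mathcal A$, and every monomial has at least two factors. By \eqref{conv}, the transform of $w^i\bar w^j$ has $[\,\cdot\,]_4$ norm at most $(C\|y\|)^{i+j}$, with the corresponding multilinear bound for differences. Summing the series and using the multiplier $\sigma k/\varpi$ completes (ii).

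By (i) and (ii), the map $T\CQ$ has Lipschitz constant at most $1/2$ on the ball $\|y\|\le2C\ep_0a^{1/2}$ if $\ep_0$ is small. The contraction mapping theorem gives (iii). \qed

\section{Nondegeneracy of the vortex core}\label{app:core}

We prove Lemma \ref{lem:core} by the implicit function theorem in $C(\mathbb B)\times\R^3$, at the solution $(\mu,\beta)=(\mu^*,0)$. The positivity statement follows from $\phi^*\ge\Gamma(3/2)>0$ for $|x|\ge3/2$. The linearization of \eqref{core} is
\[
(\dot\mu,\dot\beta)\mapsto\Big(\dot\mu-f'(\phi^*)(\Gamma*\dot\mu+\dot\beta),\ \int\dot\mu\,dx,\ \int x\dot\mu\,dx\Big).
\]
It is a compact perturbation of the identity, so it suffices to show that it is injective.

Let $(\dot\mu,\dot\beta)$ lie in the kernel, and put $\varphi=\Gamma*\dot\mu+\dot\beta$. Then
\[
\Delta\varphi=f'(\phi^*)\varphi\quad\text{in }\R^2,\qquad \varphi=\dot\beta+O(|x|^{-2})\quad\text{at infinity}.
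\]
The coefficient $f'(\phi^*)$ is supported in $9/10\le r\le1$, where $r=|x|$. Each angular Fourier coefficient $\varphi_n$ of $\varphi$ satisfies
\[
r^{-1}(r\varphi_n')'-n^2r^{-2}\varphi_n=f'(\phi^*)\varphi_n .
\]
The positive function $\varrho=\p_r\phi^*$ solves this equation with $n=1$. It is a multiple of $r$ near $0$ and equals $1/(2\pi r)$ for $r\ge1$.

For $n=1$, regularity at $0$ makes $\varphi_1$ a multiple of $\varrho$. But for $r\ge1$ it is a multiple of $r$. So $\varphi_1=0$.

For $n\ge2$, the quotient $u=\varphi_n/\varrho$ tends to $0$ as $r\to0$ and as $r\to\infty$, and it solves
\[
(r\varrho^2u')'=(n^2-1)\varrho^2u/r .
\]
By the maximum principle, $u=0$.

For $n=0$, the function $\varphi_0$ is constant for $r\le9/10$, and $\varphi_0'(1)=0$. Suppose that $\varphi_0\not\equiv0$, and normalize $\varphi_0(0)=1$. Put $\mathsf V=-f'(\phi^*)=|\p_r\mu^*|/\varrho\ge0$. For $r\ge9/10$ we have $r\varrho=\int_0^rs\mu^*\,ds\ge\frac{81}{200}\mu^*(0)$, and so
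\[
0<\int_0^1r\mathsf V\,dr\le\frac{200}{81}<3 .
\]
Now $r\varphi_0'=-\int_0^rs\mathsf V\varphi_0\,ds$. As long as $\varphi_0\ge0$, it is nonincreasing and $|r\varphi_0'|\le3$. Hence $\varphi_0\ge1-3\log(10/9)>0$ on $[0,1]$. This gives $\varphi_0'(1)<0$, a contradiction.

Thus $\varphi=0$, and so $\dot\mu=0$ and $\dot\beta=0$. \qed

\begin{thebibliography}{99}

\bibitem{Bab} K.~I. Babenko, \emph{Some remarks on the theory of surface waves of finite amplitude}, Soviet Math. Dokl. 35 (1987).

\bibitem{Bea} J.~T. Beale, \emph{Exact solitary water waves with capillary ripples at infinity}, Comm. Pure Appl. Math. 44 (1991).

\bibitem{BDT} B.~Buffoni, E.~N. Dancer, and J.~F. Toland, \emph{The regularity and local bifurcation of steady periodic water waves}, Arch. Ration. Mech. Anal. 152 (2000).

\bibitem{CVWW} R.~M. Chen, K.~Varholm, S.~Walsh, and M.~H. Wheeler, \emph{Vortex-carrying solitary gravity waves of large amplitude}, Comm. Math. Phys. (2025); arXiv:2404.08074.

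\bibitem{CWW} R.~M. Chen, S.~Walsh, and M.~H. Wheeler, \emph{Existence, nonexistence, and asymptotics of deep water solitary waves with localized vorticity}, Arch. Ration. Mech. Anal. 234 (2019).

\bibitem{Cro} D.~G. Crowdy, \emph{Exact solutions for steadily travelling water waves with submerged point vortices}, J. Fluid Mech. 954 (2023), A47.

\bibitem{DDMW} J.~D\'avila, M.~del Pino, M.~Musso, and M.~H. Wheeler, \emph{Overhanging solitary water waves}, arXiv:2409.01182.

\bibitem{DZ1} L.~Du and C.~Zou, \emph{Capillary-gravity water waves with compactly supported vorticity I. Local constructions and regular drift}, arXiv:2610.39149.

\bibitem{DZ2} L.~Du and C.~Zou, \emph{Capillary-gravity water waves with compactly supported vorticity II. Continuation and folds of the solution curve}, arXiv:2610.39163.

\bibitem{EWZ} M.~Ehrnstr\"om, S.~Walsh, and C.~Zeng, \emph{Smooth stationary water waves with exponentially localized vorticity}, J. Eur. Math. Soc. 25 (2023).

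\bibitem{Hur} V.~M. Hur, \emph{No solitary waves exist on 2D deep water}, Nonlinearity 25 (2012).

\bibitem{HW} V.~M. Hur and M.~H. Wheeler, \emph{Overhanging and touching waves in constant vorticity flows}, J. Differential Equations 338 (2022).

\bibitem{IT} M.~Ifrim and D.~Tataru, \emph{No solitary waves in 2D gravity and capillary waves in deep water}, Nonlinearity 33 (2020).

\bibitem{Le} H.~Le, \emph{On the existence and instability of solitary water waves with a finite dipole}, SIAM J. Math. Anal. 51 (2019).

\bibitem{LWZ} Y.~Long, Y.~Wang, and C.~Zeng, \emph{Concentrated steady vorticities of the Euler equation on 2-d domains and their linear stability}, J. Differential Equations 266 (2019).

\bibitem{Mir} C.~Miranda, \emph{Un'osservazione su un teorema di Brouwer}, Boll. Un. Mat. Ital. (2) 3 (1940).

\bibitem{SWZ} J.~Shatah, S.~Walsh, and C.~Zeng, \emph{Travelling water waves with compactly supported vorticity}, Nonlinearity 26 (2013), 1529--1564.

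\bibitem{ST} J.~Shelton and P.~H. Trinh, \emph{Exponential asymptotics and the generation of free-surface flows by submerged line vortices}, arXiv:2210.10333.

\bibitem{SlWZ} G.~Slease, S.~Walsh, and R.~Zhong, \emph{Existence and stability of capillary-gravity wave-borne vortices}, arXiv:2609.29791.

\bibitem{SVS} D.~Smets and J.~Van Schaftingen, \emph{Desingularization of vortices for the Euler equation}, Arch. Ration. Mech. Anal. 198 (2010).

\bibitem{Var} K.~Varholm, \emph{Solitary gravity-capillary water waves with point vortices}, Discrete Contin. Dyn. Syst. 36 (2016).

\bibitem{VWW} K.~Varholm, E.~Wahl\'en, and S.~Walsh, \emph{On the stability of solitary water waves with a point vortex}, Comm. Pure Appl. Math. 73 (2020).

\end{thebibliography}

\end{document}
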